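\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\def\R{{\bf R}}
\def\Z{{\bf Z}}
\def\N{{\bf N}}
\def\Q{{\bf Q}}
\def\F{{\bf F}}
\def\kk{{\bf k}}
\def\Lm{\Lambda}
\def\Om{\Omega}
\def\Tor{{\rm Tor}}
\def\Ext{{\rm Ext}}
\def\cone{{\rm cone}}
\def\<{\langle}
\def\>{\rangle}
\def\hb{\hfill\rule{0.14cm}{0.18cm}}
\title{Twisted loop spaces and multiplicity of non-contractible closed geodesics in every homotopy class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it Let $M$ be a closed manifold with finite fundamental group. We prove that every Finsler metric on $M$ has infinitely many distinct closed geodesics in every non-trivial free homotopy class, unless the based loop homology of the universal cover grows polynomially over every field. If this homology grows exponentially over some field and the metric is bumpy, then the number of closed geodesics in each class has a positive exponential growth rate. Both results come from a computation of the growth of the mod $p$ homology of the loop space twisted by a map of finite order. It gives a necessary and sufficient condition for the Betti numbers of this space to be bounded. The proofs combine an estimate for the twisted conjugation action of the loop group, the theory of Hopf algebras of finite depth, and Higman's theorem on automorphisms without fixed points.}
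\end{abstract}

\section{Introduction and main results}

This paper studies which closed manifolds with finite fundamental group can have only finitely many closed geodesics in some non-trivial free homotopy class.

Let $(M,F)$ be a closed connected Finsler manifold, reversible or not. The iterates of a closed geodesic $c:\R/\Z\to M$ are the curves $c^m(t)=c(mt)$, $m\in\N$. We call $c$ {\it prime} if it is not a proper iterate, and we identify prime closed geodesics which differ by a shift of the parameter. The metric is {\it bumpy} if no closed geodesic has $1$ as an eigenvalue of its linearized Poincar\'e map. For $g\in\pi_1(M)$ let $\Lm_gM$ be the corresponding component of the free loop space. Denote by $N_g(T)$ the number of prime closed geodesics having an iterate in $\Lm_gM$ of length at most $T$. We say that the class of $g$ contains {\it infinitely many distinct} closed geodesics if $N_g(\infty)=\infty$.

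Most of the work on non-contractible closed geodesics with finite fundamental group concerns spherical space forms. The Katok metrics on $\mathbb{R}P^n$ have only $2[\frac{n+1}{2}]$ of them. H.~Liu \cite{Liu} conjectured that this number is a lower bound for all Finsler metrics, and proved it for bumpy metrics under a pinching condition. For further results on space forms see \cite{Tai}, \cite{LiX}, \cite{LLX}, \cite{LiQ}, and for generic Riemannian metrics on other manifolds see \cite{BTZ}. As is pointed out in \cite{Liu}, the obstacle to treating general manifolds is that little is known about the topology of the components $\Lm_gM$.

The component $\Lm_gM$ is finitely covered by a {\it twisted loop space}
$$\Lm^fX=\{\gamma:\R\to X\mid \gamma(t+1)=f(\gamma(t))\},$$
where $X$ is the universal cover and $f=g$. Such spaces were studied with rational coefficients by Grove and Tanaka \cite{GrT}, by Grove, Halperin and Vigu\'e-Poirrier \cite{GHV}, and by Grove and Halperin \cite{GrH}. Their results show that $N_g(\infty)=\infty$ if $X$ is {\it rationally hyperbolic}, that is, if $\pi_*(X)\otimes\Q$ is infinite-dimensional. The method rests on making $f$ act semisimply on a Sullivan model. It does not see torsion, and it has no counterpart in a characteristic which divides the order of $f$.

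Let $p$ be a prime. A simply connected finite complex $X$ is {\it $\F_p$-elliptic} if $\dim H_{\le N}(\Om X;\F_p)$ is bounded by a polynomial in $N$. It is {\it elliptic} if it is $\F_p$-elliptic for every $p$. For a self-map $f$ of $X$ we put
\begin{equation}\label{Af}
A_f=H^*(\Om X;\F_p)\big/\big(y-f^*y\ :\ y\in H^*(\Om X;\F_p)\big),
\end{equation}
the quotient by the ideal generated by the indicated elements. Our results are the following.

{\bf Theorem 1.1.} {\it Let $M$ be a closed manifold with finite fundamental group whose universal cover is not elliptic. Then for every Finsler metric on $M$, every non-trivial free homotopy class contains infinitely many distinct closed geodesics.

If the universal cover is elliptic, the same conclusion holds for the class of $g\ne1$ unless $\dim(A_g)^{\le N}=O(N)$ for every prime $p$.}

{\bf Theorem 1.2.} {\it Let $M$ be a closed manifold with finite fundamental group whose universal cover $X$ is not elliptic. Let $F$ be a bumpy Finsler metric on $M$ and let $g\neq1$. Then $N_g(T)$ is not bounded by any polynomial in $T$. If $H_*(\Om X;\F_p)$ grows exponentially for some $p$, in particular if $X$ is rationally hyperbolic, then
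$$\limsup_{T\to\infty}\frac{\log N_g(T)}{T}>0.$$}

{\bf Theorem 1.3.} {\it Let $X$ be a simply connected finite complex, $f:X\to X$ a homeomorphism of finite order and $p$ any prime. Put $b_d=\dim H_d(\Lm^fX;\F_p)$.

(i) If $X$ is not $\F_p$-elliptic, then $b_d$ is not bounded by any polynomial in $d$. Moreover $\sum b_dt^d$ has the same radius of convergence as the Poincar\'e series of $H_*(\Om X;\F_p)$.

(ii) If $X$ is $\F_p$-elliptic, then $\sum b_dt^d$ and the Poincar\'e series of $A_f$ are rational functions with poles of the same order at $t=1$.

(iii) The sequence $\{b_d\}$ is bounded if and only if $\dim(A_f)^{\le N}=O(N)$.}

{\bf Remark 1.4.} (i) Some hypothesis on the universal cover is needed in Theorem 1.1, as the Katok metrics show. The theorem says that the finite counting problem of \cite{Liu} can arise only on a very restricted class of manifolds. We do not settle the conjectured value $2[\frac{n+1}{2}]$ on $\mathbb{R}P^n$ itself. To illustrate the gain over \cite{GrH}, consider dimension five. The rational theory leaves open all universal covers with second Betti number at most one, which form an infinite family. Only four of them are elliptic \cite{PaP}, namely $S^5$, $SU(3)/SO(3)$ and the two $S^3$-bundles over $S^2$.

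(ii) For $f={\rm id}$, Theorem 1.3 (iii) and McCleary's theorem \cite{McC} give the mod $p$ form of the theorem of Vigu\'e-Poirrier and Sullivan \cite{ViS}. This form was obtained under additional hypotheses in \cite{HaV} and \cite{JoM}, and it has been announced in general in the preprints \cite{San} and \cite{Ndo}. For earlier results on exponential growth in the untwisted case see \cite{Lam} and \cite{FHT5}. Our subject is the case $f\ne{\rm id}$, and none of these results is used. In this case the criterion can no longer be that $H^*(X;\F_p)$ has one generator. For example, $f(x,y)=(y,-x)$ generates a free action of $\Z/4$ on $S^2\times S^2$, and its twisted loop space is that of the antipodal map of $S^2$.

(iii) Two difficulties are specific to $f\neq{\rm id}$. First, the fibration $\Lm^fX\to X$ has in general no section. In Section 3 we replace the constant loops by one orbit of the twisted conjugation action. Second, the resulting estimate is useful only if $f$ fixes many primitive classes in $H_*(\Om X;\F_p)$. We prove this in Section 4 by adapting Khukhro's method of graded centralizers \cite{Khu} to the Hopf algebras of finite depth studied by F\'elix, Halperin and Thomas. The proof of Theorem 1.3 (ii) uses the lifting of $p$-th powers of central classes due to Jones and McCleary \cite{JoM}, together with Koszul objects as in \cite{DGI}.

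Throughout, $[a]$ is the integer part of $a$ and $\kk$ is an algebraic closure of $\F_p$. Homology has coefficients in $\kk$, which does not change any dimension. For a graded vector space $V$ we write $V(t)=\sum_d\dim V_d\,t^d$, and $\ll$ denotes coefficientwise inequality of power series. The letters $C$ and $\epsilon$ denote positive constants which may change from line to line.

\section{Morse theory of closed geodesics in a given homotopy class}

In this section $(M,F)$ is a closed Finsler manifold of dimension $n$ with finite fundamental group $\pi$. We write $X$ for the universal cover, fix $g\in\pi\setminus\{1\}$, and put $b_d=\dim H_d(\Lm^gX)$. We use $H^1$-curves, which does not affect the homotopy type. The projection $\Lm^gX\to\Lm_gM$ is a covering with at most $|\pi|$ sheets. The energy $E(\gamma)=\frac12\int_0^1F(\dot\gamma)^2dt$ lifts to $\Lm^gX$ and satisfies the Palais--Smale condition there. Over the orbit $S^1\cdot c$ of a closed geodesic $c\in\Lm_gM$ lie at most $|\pi|$ critical circles. We denote the Morse index of $c$ by $i(c)$.

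{\bf Proposition 2.1.} (Gromoll and Meyer \cite{GrM}; for Finsler metrics see \cite{Mat}, \cite{Lu}) {\it For every prime closed geodesic $c$ there are $\hat i(c)\ge0$ and $C>0$ such that $|i(c^m)-m\hat i(c)|\le C$ for all $m$, and such that the following holds whenever $S^1\cdot c^m$ is an isolated critical orbit. The local homology at $c^m$ of the restriction of $E$ to a slice transverse to the orbit has total dimension at most $C$, and it lies in degrees between $i(c^m)$ and $i(c^m)+2n$.}

The proof compares $c^m$ with one of finitely many iterates $c^{m'}$, where $m'$ divides $m$. Such an iterate is isolated as soon as $c^m$ is, so nothing has to be assumed about the other iterates.

{\bf Corollary 2.2.} {\it If $N_g(\infty)<\infty$, then the sequence $\{b_d\}$ is bounded.}

{\bf Proof.} All critical circles in $\Lm^gX$ are isolated, and they lie over iterates of finitely many prime closed geodesics. By the Wang sequence, a circle over $c^m$ has local homology of dimension at most $2C$, in degrees between $i(c^m)$ and $i(c^m)+2n+1$. If $\hat i(c)>0$, a bounded number of iterates of $c$ contribute to each degree. If $\hat i(c)=0$, none contributes to large degrees. Hence the Morse inequalities bound $b_d$ uniformly for large $d$. Every $b_d$ is finite by the Serre spectral sequence of $\Om X\to\Lm^gX\to X$. \hb

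The next lemma is Gromov's argument \cite{Gro}, written for twisted loops.

{\bf Lemma 2.3.} {\it There is $C>0$ such that every class in $H_d(\Lm^gX)$ is represented in the sublevel set $\{E\le C(d+1)^2\}$.}

{\bf Proof.} Lift a smooth triangulation of $M$ to $X$. Since $X$ is simply connected, there is a smooth homotopy $\Phi_s$ from the identity to a map $\Phi_1$ which is constant on the $1$-skeleton. For a path $\gamma:[0,1]\to X$, let $\Psi\gamma$ be the concatenation of the track $s\mapsto\Phi_s(\gamma(0))$, the path $\Phi_1\circ\gamma$ and the reversed track of $\gamma(1)$. This defines a self-map $\Psi$ of $\Lm^gX$ homotopic to the identity.

Let $W_N\subset X^N$ consist of the tuples $(x_0,\dots,x_{N-1})$ such that $x_j$ and $x_{j+1}$ lie in a common simplex for all $j$, where $x_N=gx_0$. It is a subcomplex for the product cell structure, and linear interpolation maps it into $\Lm^gX$.

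Consider a map $u:Y\to\Lm^gX$ from a finite simplicial complex of dimension $d$. Take $N$ large and subdivide $Y$ finely. For every vertex $v$ of $Y$ we can then choose vertices $u_j(v)$ of $X$, with $u_N=gu_0$, whose open stars contain $u(y)(t)$ for all $y$ in the star of $v$ and $|t-j/N|\le1/N$. The simplicial maps $u_j$ define a map $Y\to W_N$, linearly homotopic to $u$ in $\Lm^gX$. By cellular approximation we may deform it into the $d$-skeleton of $W_N$. There at most $d$ of the $x_j$ fail to be vertices, so at most $2d$ segments of the path leave the $1$-skeleton. After applying $\Psi$, all paths of the family have length at most $C(d+1)$. Reparametrizing each path proportionally to the sum of its arc length and its old parameter gives the energy bound. \hb

{\bf Corollary 2.4.} {\it If $F$ is bumpy, there is $C>0$ such that
$\sum_{d\le N}b_d\le CN\cdot N_g(CN)$ for all $N\in\N$.}

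{\bf Proof.} Each critical circle contributes at most $2$ to the Morse inequalities. A prime closed geodesic has at most $T/\ell$ iterates of length at most $T$, where $\ell>0$ is the least length of a closed geodesic. Now apply Lemma 2.3. \hb

\section{A lower bound for the Betti numbers of twisted loop spaces}

In Sections 3--5, $X$, $f$, $p$ and $b_d$ are as in Theorem 1.3, and $n=\dim X$. We assume that $\tilde H_*(X)\ne0$, since otherwise the theorem is trivial.

Let $G$ be the realization of the Kan loop group of $X$. It is a connected topological group with $BG\simeq X$, and there is a homomorphism $\theta:G\to G$ with $B\theta\simeq f$. We write
$$H=H_*(G),\qquad A=H^*(G),\qquad I=A^{>0}.$$
The spaces $H$ and $A$ are dual connected Hopf algebras of finite type. The automorphisms $\theta_*$ and $\theta^*$ are those induced by $f$. Let $P\subset H$ be the graded Lie algebra of primitive elements and $P^f$ its subspace of $f$-fixed elements. The space $P$ is dual to $I/I^2$. By Borel's theorem \cite{MiM}, a connected commutative Hopf algebra of finite type over $\kk$ is a tensor product of algebras with one generator. For $A$, the generators have Poincar\'e series $P(t)$. Let $\rho\in(0,1]$ be the minimum of $1$ and the radius of convergence of $H(t)=A(t)$.

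Denote by $G^\theta$ the space $G$ with the action $x\cdot y=xy\theta(x)^{-1}$. The space $\Lm^fX$ is the homotopy pullback of the diagonal $X\to X\times X$ along $({\rm id},f)$. The diagonal is the Borel construction for the action $(x,x')\cdot y=xyx'^{-1}$ of $G\times G$ on $G$. Therefore $\Lm^fX\simeq EG\times_GG^\theta$.

Let $R=C_*(G)$ be the differential graded algebra of singular chains. By an $R$-module we mean a differential graded module, and maps are taken in the derived category. We use the standard isomorphisms (cf. \cite{FHT4})
\begin{equation}\label{tor}
\Tor^R(\kk,\kk)=H_*(X),\qquad \Ext_R(\kk,\kk)=H^*(X),\qquad \Tor^R(\kk,C_*(G^\theta))=H_*(\Lm^fX).
\end{equation}
Since $H_0(R)=\kk$, every $R$-module $U$ with homology bounded below has a {\it minimal cell model} $R\otimes V$, where $V\cong\Tor^R(\kk,U)$ and each $R\otimes V_{\le j}$ is a submodule. It is obtained by attaching cells, degree by degree, along a basis of the lowest homology group of the mapping cone. In particular $H_*(U)(t)\ll H(t)V(t)$. We write $\tau_{\ge a}U\to U\to\tau_{<a}U$ for the Postnikov truncations.

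A map of $R$-modules is a {\it ghost} if it is zero in homology. We need the following form of the well-known ghost lemma (cf. \cite{Chr}).

{\bf Lemma 3.1.} {\it (a) A composite of $n+1$ ghosts is zero.

(b) Let $u$ be a composite of $n+1$ maps, each of which is zero in homology in degrees $<D$. Then $u\circ v=0$ for every map $v$ whose source is a cell module with all cells in degrees $<D$.}

{\bf Proof.} (a) We have $\Tor^{R\otimes R^{op}}(\kk,R)=H_*(X)$. So the bimodule $R$ has a cell model with cells in degrees $0,\dots,n$. Tensoring this model with a module $U$ shows that $U$ is equivalent to a module with a filtration whose $n+1$ quotients have the form $R\otimes W$, with $W$ a complex of vector spaces. A ghost with source $R\otimes W$ is zero. By induction, a composite of $j$ ghosts vanishes on the $j$-th stage of the filtration.

(b) By (a), $\tau_{<D}u=0$. Hence $u\circ v$ lifts to $\tau_{\ge D}$ of the target of $u$. Every map from a cell module with cells in degrees $<D$ to a module with homology in degrees $\ge D$ is zero. \hb

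Consider the orbit map
$$\varphi:G\to G^\theta,\qquad\varphi(x)=x\theta(x)^{-1}.$$
It is equivariant when $G$ acts on the source by left translation. Put $J=\ker\varphi^*\subset I$ and $B=\varphi^*(A)\cong A/J$.

{\bf Lemma 3.2.} {\it We have $A(t)=B(t)A_f(t)$, and $A_f(t)\ge2^{P^f(t)}$ for $0<t<1$. For $0<t<\rho$ and $K\in\N$,}
\begin{equation}\label{JK}
(A/J^K)(t)\le A(t)\,(1+P(t))^{4K}\,2^{-P^f(t)}.
\end{equation}

{\bf Proof.} Equivariance of $\varphi$ gives $\Delta(B)\subset A\otimes B$. Hence $S=A/B^{>0}A$ is a quotient Hopf algebra of $A$, and the coaction $A\to A\otimes S$ is $B$-linear. The map $\varphi^*$ is the convolution product of the identity and the convolution inverse of $\theta^*$. So an algebra map $\psi$ from $A$ to a graded commutative algebra kills $B^{>0}$ exactly when $\psi=\psi\theta^*$. Thus $S$ is the algebra $A_f$ of (\ref{Af}), with scalars extended to $\kk$.

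Lift a homogeneous basis $\{\bar s_i\}$ of $S$ to elements $s_i\in A$. They generate $A$ over $B$. Suppose that $\sum\beta_is_i=0$ is a non-trivial relation with $\beta_i\in B$, and let $d$ be the largest degree of an $s_i$ with $\beta_i\neq0$. Applying the coaction and taking the component in $A\otimes S^d$ gives $\sum_{|s_i|=d}\beta_i\otimes\bar s_i=0$, which is impossible. Hence $A$ is free over $B$, and $A(t)=B(t)S(t)$.

On $I/I^2$ the map $\varphi^*$ is $1-\theta^*$. So the indecomposables of $S$ are dual to $P^f$. If $d_i$ are the degrees of a basis of $P^f$, then Borel's theorem gives $S(t)\ge\prod(1+t^{d_i})\ge2^{P^f(t)}$.

Next we bound the number of generators of $J$. All $\Tor$ groups in this paragraph are graded by internal degree. For an algebra with one generator of degree $d$, the group $\Tor_j(\kk,\kk)$ has dimension at most one and lies in degrees $\ge jd$. Put $y=P(t)$. Borel's theorem gives
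$$\Tor_j^A(\kk,\kk)(t)\le y^j,\qquad\Tor_j^S(\kk,\kk)(t)\le y^j.$$
Since $A$ is graded commutative and free over $B$, there is a change of rings spectral sequence
$$E^2_{i,j}=\Tor_i^S(\kk,\kk)\otimes\Tor_j^B(\kk,\kk)\ \Longrightarrow\ \Tor_{i+j}^A(\kk,\kk).$$
Write $T_j=\Tor_j^B(\kk,\kk)(t)$. Considering the differentials which end in $E_{0,1}$ and $E_{0,2}$, we get
$$T_1\le y+y^2,\qquad T_2\le y^2+y^2T_1+y^3\le y^2+2y^3+y^4.$$
The surjection $\varphi^*:A\to B$ gives an exact sequence $\Tor_2^B(\kk,\kk)\to J/IJ\to I/I^2$. Hence
$$1+(J/IJ)(t)\le1+y+T_2\le(1+y)^4.$$
Finally, $J^j/J^{j+1}$ is generated over $A/J\cong B$ by the $j$-fold products of generators of $J$. Summing over $j<K$ gives $(A/J^K)(t)\le B(t)(1+y)^{4K}$, and (\ref{JK}) follows. \hb

{\bf Definition 3.3.} {\it For $l\in\N$, let $D(l)$ be the least degree of a non-zero element of $I^l$. Thus $D(l)\ge l$.}

The main result of this section is the following inequality.

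{\bf Theorem 3.4.} {\it For $0<t<\rho$ and $l\in\N$,}
\begin{equation}\label{key}
\sum_{d\ge D(l)}b_dt^d\ \ge\ 1-(1+P(t))^{4(n+1)l}\,2^{-P^f(t)}.
\end{equation}

{\bf Proof.} Let $Y$ be the unreduced mapping cone of $\varphi$. It is a $G$-space, and we take the cone point, which is fixed, as base point. The image of $\tilde H^*(Y)\to H^*(G^\theta)$ is $J$. Hence the equivariant diagonal map
$$\delta_K:G^\theta_+\to Y^{\wedge K}$$
has image $J^K$ in reduced cohomology. Since $J^l\subset I^l$, the map $\delta_l$ is zero in reduced homology in degrees $<D:=D(l)$.

Put $K=(n+1)l$ and $Z=Y^{\wedge l}$. Then $\delta_K$ factors as
$$G^\theta_+\to(G^\theta_+)^{\wedge(n+1)}\to Z\wedge(G^\theta_+)^{\wedge n}\to\cdots\to Z^{\wedge(n+1)}.$$
Each of the last $n+1$ maps applies $\delta_l$ to one factor. By the K\"unneth formula, each of them is zero in reduced homology in degrees $<D$.

Let $R\otimes V$ be the minimal cell model of $C_*(G^\theta)$. By (\ref{tor}) we have $\dim V_d=b_d$. By Lemma 3.1 (b), the map induced by $\delta_K$ on chains vanishes on $R\otimes V_{<D}$. So it factors through the quotient module $R\otimes V_{\ge D}$. Comparing ranks in homology, we get
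$$J^K(t)\ll H(t)\sum_{d\ge D}b_dt^d.$$
Now divide by $H(t)=A(t)$ and use (\ref{JK}). \hb

\section{Primitive classes fixed by a map of finite order}

The inequality (\ref{key}) has content only when $P^f(t)$ is large. In this section we show that $P^f$ is comparable with $P$, up to a logarithmic error.

Hopf algebras in this section are connected, cocommutative and of finite type. The {\it depth} of such an algebra $K$ is the least $d$ with $\Ext_K^d(\kk,K)\ne0$. For a set $W$ of homogeneous elements of $P$, we denote by $\<W\>$ the sub Hopf algebra of $H$ generated by $W$.

{\bf Proposition 4.1.} (F\'elix, Halperin, Lemaire and Thomas) {\it

(a) If $Y$ is simply connected, has homology of finite type and has finite Lusternik--Schnirelmann category, then $H_*(\Om Y)$ has finite depth \cite{FHLT}.

(b) A normal sub Hopf algebra of a Hopf algebra of finite depth has finite depth \cite{FHT1}.

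(c) If $K$ has finite depth, there is $r$ such that every sub Hopf algebra containing $K_{\le r}$ has finite depth \cite{FHT1}.

(d) A nilpotent Hopf algebra of finite depth is finitely generated \cite[Theorem C]{FHT2}.}

Part (b) follows from the Hochschild--Serre spectral sequence. For (c), note that $\Ext^d_K(\kk,K)$ is dual to $\Tor_d^K(K^\vee,\kk)$, where $K^\vee$ is the graded dual, and that a cycle of the bar complex involves only finitely many elements of $K$.

{\bf Lemma 4.2.} {\it Let $\sigma$ be a power of $f$ whose order is prime to $p$. Then $\<P^\sigma\>$ has finite depth.}

{\bf Proof.} Let $\Gamma$ be the group generated by $\sigma$, and $m$ its order. It acts on a functorial $p$-localization $Y$ of $X$. Let $\iota:Y'=Y^{h\Gamma}\to Y$ be the natural map from the space of homotopy fixed points. The positive-degree cohomology of $\Gamma$ with coefficients in $\pi_j(Y)$ vanishes. So $Y'$ is non-empty and simply connected, and $\iota$ identifies $\pi_*(Y')$ with $\pi_*(Y)^\Gamma$. Moreover $\sigma\iota\simeq\iota$. We replace all spaces by CW approximations.

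Let $\mu:\Om Y\to\Om Y$ be the loop product of the maps ${\rm id},\Om\sigma,\dots,\Om\sigma^{m-1}$, and let $T$ be its mapping telescope. On homotopy groups, and on primitive homology classes, $\mu$ induces $m$ times the projection onto the invariants. Hence the composite $\Om Y'\to\Om Y\to T$ is a homotopy equivalence, and the primitives of $H_*(T)$ are isomorphic to $P^\sigma$. It follows that $\Om\iota$ has a left homotopy inverse. It also follows that $H_*(\Om Y')$ is a sub Hopf algebra of $H$ whose space of primitives is exactly $P^\sigma$.

We now use the argument of the mapping theorem (cf. \cite{FeH}). Let $Q$ be the homotopy fiber of $\iota$. The left inverse of $\Om\iota$ and the connecting map give an equivalence $\Om Y\to\Om Y'\times Q$. So the connecting map has a homotopy section, and $Q\to Y'$ is null-homotopic. Make $\iota$ a fibration. The preimage of an open set which is contractible in $Y$ can be deformed into $Q$, and so it is contractible in $Y'$. The space $Y$ has finite category, since it is equivalent to a finite-dimensional complex. Hence $Y'$ has finite category.

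By Proposition 4.1 (a), $H_*(\Om Y')$ has finite depth. Its primitives are stable under the adjoint action, so they generate a normal sub Hopf algebra. Now apply Proposition 4.1 (b). \hb

{\bf Definition 4.3.} {\it A graded vector space $W$ is {\bf small} if there is $C\in\N$ such that
$$\dim W_{\le x}\le C\big(\dim P^f_{\le x+C}+\log(x+2)\big)\qquad\mbox{for all }x\ge0.$$}

Subspaces, quotients, shifts and extensions of small spaces are small.

{\bf Lemma 4.4.} {\it Let $L\subset P$ be a graded Lie subalgebra such that $\<L\>$ has finite depth. Let $\mathfrak n\subset L$ be the span of the homogeneous elements $x$ for which $[x,L]$ is small. Then $\mathfrak n$ is small.}

{\bf Proof.} Since $[[x,y],L]\subset[x,L]+[y,[x,L]]$, the space $\mathfrak n$ is an ideal. So $\<\mathfrak n\>$ is normal in $\<L\>$ and has finite depth. Choose $r$ for $\<\mathfrak n\>$ as in Proposition 4.1 (c).

Suppose that $\mathfrak n$ is not small. The centralizer in $\mathfrak n$ of finitely many homogeneous elements $x_i\in\mathfrak n$ is the kernel of a map to the small space $\bigoplus[x_i,L]$. So this centralizer is not small. We choose homogeneous elements $y_1,y_2,\ldots\in\mathfrak n$ inductively so that
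$$[y_j,\mathfrak n_{\le r}]=0,\qquad[y_j,y_i]=0\ \mbox{ for }i<j,\qquad y_j\notin\<y_1,\dots,y_{j-1}\>.$$
This is possible. Indeed, by \cite{MiM} the primitives of $\<y_1,\dots,y_{j-1}\>$ lie in the span of the powers $y_i^{p^a}$ and $y_i^{2p^a}$, with $i<j$ and $a\ge0$. This span has logarithmic growth, so it is small.

The Hopf algebra $K=\<y_1,y_2,\dots\>$ is not finitely generated. It is nilpotent, because the only brackets of generators which may be non-zero are the central elements $[y_j,y_j]$. It is normal in $\<\mathfrak n_{\le r},y_1,y_2,\dots\>$, which has finite depth by the choice of $r$. This contradicts Proposition 4.1 (b) and (d). \hb

Higman's theorem \cite{Hig} (see also \cite[Chapter 4]{Khu}) states that for a prime $q$, a Lie ring graded by $\Z/q$ with vanishing zero component is nilpotent, of class bounded in terms of $q$. Apply it to a free Lie ring modulo the ideal generated by its zero component, and take the multilinear part. This gives the following statement.

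{\bf Lemma 4.5.} {\it For every prime $q$ there is $w\in\N$ with the following property. Assign arbitrary weights in $\Z/q$ to variables $y_1,\dots,y_w$. Then $[\cdots[[y_1,y_2],y_3],\dots,y_w]$ is an integral combination of multilinear commutators in $y_1,\dots,y_w$, each of which contains a subcommutator of weight zero. Here single variables and the whole commutator count as subcommutators.}

Since this is a multilinear identity, it holds, with the Koszul signs, for graded commutators in $H$.

{\bf Theorem 4.6.} {\it The space $P$ is small. Consequently there is $C>0$ such that, for $0<t<1$,}
\begin{equation}\label{comp}
P(t)\le C\,t^{-C}P^f(t)+C\log\frac2{1-t}.
\end{equation}

{\bf Proof.} Write the order of $f$ as $p^aq_1\cdots q_s$ with primes $q_i\ne p$. Put $\sigma_0=f^{p^a}$ and $\sigma_i=\sigma_{i-1}^{q_i}$, so that $\sigma_s={\rm id}$. On $P^{\sigma_0}$ we have $(f_*-1)^{p^a}=0$. Hence $\dim P_d^{\sigma_0}\le p^a\dim P_d^f$ for all $d$, and $P^{\sigma_0}$ is small. We show by induction that every $P^{\sigma_i}$ is small.

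Put $L=P^{\sigma_i}$ and $q=q_i$. The eigenspaces of $\sigma_{i-1}$ define a weight decomposition $L=\bigoplus_{\alpha\in\Z/q}L^{(\alpha)}$. The space $L^{(0)}=P^{\sigma_{i-1}}$ is small by the induction hypothesis. By Lemmas 4.2 and 4.4, the ideal $\mathfrak n\subset L$ is small. Suppose that $L$ is not small. We construct elements $y_1,\dots,y_w\in L$, homogeneous for both degree and weight, such that for each $j$:
\begin{itemize}
\item[(1)] every commutator of weight zero in distinct elements among $y_1,\dots,y_j$ vanishes;
\item[(2)] $u_j:=[\cdots[y_1,y_2],\dots,y_j]$ does not lie in $\mathfrak n$.
\end{itemize}

Suppose that $y_1,\dots,y_{j-1}$ have been chosen. For $y_j\in L^{(\alpha)}$, condition (1) says that $y_j$ lies in the common kernel $Z^{(\alpha)}$ of finitely many homogeneous linear maps $L^{(\alpha)}\to L^{(0)}$. Put $Z=\bigoplus Z^{(\alpha)}$. Then $L/Z$ is small.

If $j=1$, then $Z\not\subset\mathfrak n$, because $L$ is not small. If $j>1$, then $[u_{j-1},Z]\not\subset\mathfrak n$. For otherwise $[u_{j-1},L]$ would be small, contrary to (2) for $u_{j-1}$. In both cases some homogeneous $y_j$ in some $Z^{(\alpha)}$ satisfies (2). This completes the construction.

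By (1) and Lemma 4.5 we have $u_w=0$, which contradicts (2). So $L$ is small, and by induction $P$ is small.

To obtain (\ref{comp}), multiply the inequality of Definition 4.3 for $P$ by $(1-t)t^x$ and sum over the integers $x\ge0$. For the last term use the concavity of the logarithm. \hb

\section{Growth of the homology of twisted loop spaces}

In this section we prove Theorem 1.3. We first collect the facts about based loop spaces that we need.

{\bf Proposition 5.1.} (F\'elix, Halperin and Thomas) {\it

(a) If $X$ is not $\F_p$-elliptic, there is $\epsilon>0$ such that $\dim H_{\le N}\ge e^{\epsilon\sqrt N}$ for infinitely many $N$ \cite{FHT1}, \cite{FHT3}.

(b) If $X$ is $\F_p$-elliptic, then $H$ is a finitely generated module over a finitely generated central sub Hopf algebra \cite[Theorems B and C]{FHT2}.}

The next lemma goes back to Anick \cite{Ani}. We include a short proof.

{\bf Lemma 5.2.} {\it If $\rho<1$, then $P(t)\to\infty$ as $t\nearrow\rho$.}

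{\bf Proof.} By Borel's theorem, $H(t)\le\exp\big(P(t)/(1-t)\big)$. So it suffices to prove that $H(\rho)=\infty$. Suppose not, and put $s_a=\sum_{d\ge a}\dim H_d\,\rho^d$ and $\beta=\dim H_*(X)$.

For every module $U$ with homology in non-negative degrees we have $\Tor^R(\kk,U)(t)\ll H_*(X)(t)\,H_*(U)(t)$. Apply this to $\tau_{<a}R$ and use the long exact sequence. It follows that $\Tor^R(\kk,\tau_{\ge a}R)$ vanishes in degrees $>a+n$. Applying the same inequality to $\tau_{\ge a}R$, we get
$$\Tor^R(\kk,\tau_{\ge a}R)(\rho)\le\beta\,(s_a-s_{a+n+1}).$$
The minimal cell model of $\tau_{\ge a}R$ now gives $s_a\le\beta H(\rho)(s_a-s_{a+n+1})$. So $s_a$ decays exponentially in $a$, and $H(t)$ converges for some $t>\rho$. This is a contradiction. \hb

{\bf Lemma 5.3.} {\it Let $h\ge n$ be a power of $p$. Then $y^h=0$ for every homogeneous $y\in I$. In particular $H(t)\le\exp(hP(t))$ for $0<t<1$.}

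{\bf Proof.} We may work over $\F_p$. By Rector \cite{Rec} and Smith \cite{Smi}, the Eilenberg--Moore filtration $F_0\subset F_1\subset\cdots$ of $H^*(\Om X)$ is stable under the Steenrod operations. The quotient $F_s/F_{s-1}$ is a subquotient of the $s$-th tensor power of the desuspension of $\tilde H^*(X)$. So it lies in degrees between $s$ and $s(n-1)$. A class $y$ of degree $d>0$ therefore lies in $F_d$, and $F_d$ vanishes above degree $d(n-1)$. If $p$ and $d$ are odd, then $y^2=0$. Otherwise $y^h$ is obtained from $y$ by Steenrod operations and has degree $hd>d(n-1)$, so it is zero. The last assertion follows from Borel's theorem. \hb

{\bf Proof of Theorem 1.3 (i).} The Serre spectral sequence gives $\sum b_dt^d\ll H_*(X)(t)\,H(t)$. So the radius of convergence of $\sum b_dt^d$ is at least $\rho$. We distinguish two cases.

{\it Case 1: $\rho<1$.} By Lemma 5.2 and (\ref{comp}), as $t\nearrow\rho$ we have $P(t)\to\infty$ and $P^f(t)\ge\epsilon P(t)$. For fixed $l$, the right hand side of (\ref{key}) therefore tends to $1$. Hence $\sum_{d\ge l}b_d\rho^d\ge1$ for every $l$, so $\sum b_d\rho^d$ diverges. This proves both assertions.

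{\it Case 2: $\rho=1$.} It suffices to show that $b_d$ is not polynomially bounded. Suppose that it is. Put $\nu(x)=\dim P_{\le x}$ and $t=e^{-1/\tau}$. Then $P(t)\ge\nu(\tau)/3$.

Consider a large $\tau$ with $\nu(\tau)\ge\tau^{1/2}$, and let $l=[\nu(\tau)^{0.99}]$. By (\ref{comp}) we have $P^f(t)\ge\epsilon P(t)$, while $l\le(3P(t))^{0.99}$. So the right hand side of (\ref{key}) is at least $1/2$. The left hand side is at most $C\tau^Ce^{-D(l)/(2\tau)}$. Therefore
\begin{equation}\label{Dl}
D\big([\nu(\tau)^{0.99}]\big)\le C\tau\log\tau\qquad\mbox{for all large $\tau$ with }\nu(\tau)\ge\tau^{1/2}.
\end{equation}
Since $D(l)\ge l$, this gives $\nu(x)\le C_1x^{5/4}$ for all $x\ge1$ and some constant $C_1$.

We use this to improve the lower bound for $D(l)$. The ideal $I^l$ is spanned by the monomials with at least $l$ factors in the Borel generators of $A$. By Lemma 5.3, a non-zero monomial has at most $h\nu(x)$ factors of degree $\le x$. For large $l$ choose $x$ with $hC_1x^{5/4}=l/2$. Then $D(l)\ge xl/2\ge\epsilon\,l^{9/5}$. Substituting this into (\ref{Dl}), we get $\nu(x)\le Cx^{3/5}$ for all $x\ge1$.

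Hence $P(t)\le C\tau^{3/5}$ for all $\tau\ge1$. By Lemma 5.3,
$$\dim H_{\le N}\le t^{-N}H(t)\le\exp\big(N/\tau+C\tau^{3/5}\big).$$
The choice $\tau=N^{5/8}$ gives $\dim H_{\le N}\le\exp(CN^{3/8})$. This contradicts Proposition 5.1 (a). \hb

For the elliptic case we use the Hochschild cohomology $HH^*(R)=\Ext_{R\otimes R^{op}}(R,R)$. It is a graded commutative ring with a natural homomorphism to the center of $H$. The following is the argument of \cite[Lemma 2.3]{JoM}.

{\bf Lemma 5.4.} {\it If $z\in H$ is central and has even degree, then $z^{p^n}$ lifts to $HH^*(R)$.}

{\bf Proof.} Filter the coefficient bimodule by the ideals $\tau_{\ge a}R$. This gives a multiplicative spectral sequence from $H^*(X)\otimes H$ to $HH^*(R)$. It converges because the bimodule $R$ has a finite cell model. Its differentials raise the degree in $H^*(X)$ by increasing amounts, so at most $n$ of them are non-zero. Each is a derivation, and so it kills the $p$-th power of a central element of even degree. \hb

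{\bf Proof of Theorem 1.3 (ii).} Let $Z\subset H$ be a central sub Hopf algebra as in Proposition 5.1 (b). Replacing $Z$ by the algebra generated by its translates under $f$, we may assume that it is $f$-invariant. Put $U=C_*(G^\theta)$, so that $H_*(U)=H$ as a vector space.

Since $Z$ is commutative and cocommutative, $\varphi_*$ restricts to a Hopf algebra map $Z\to Z$. Since $Z$ is central, an element $z\in Z$ acts on $H_*(U)$ as multiplication by $\varphi_*(z)$. Put $Z'=\varphi_*(Z)$, and let $r$ and $s$ be the Krull dimensions of $Z$ and $Z'$. The space $\varphi_*(H)$ is dual to $B$. It contains $Z'$, and it is a finitely generated $Z'$-module because $\varphi_*(zy)=\varphi_*(z)\varphi_*(y)$. By Lemma 3.2, $A_f(t)=H(t)/B(t)$ is therefore rational, with a pole of order $r-s$ at $t=1$. We must show the same for $T=\Tor^R(\kk,U)=H_*(\Lm^fX)$.

The algebra $H$ is free over its sub Hopf algebras $Z$ and $Z'$ \cite{MiM}. Each of these is the tensor product of a polynomial algebra and a finite-dimensional algebra. So $H$ is a Cohen--Macaulay $Z$-module, and the polynomial generators $a_1,\dots,a_s$ of $Z'$ form a regular sequence on $H$. Extend them to a homogeneous system of parameters $a_1,\dots,a_r$ of $Z$. Then $H$ is free of finite rank over $\kk[a_1,\dots,a_r]$. For $i\le s$ write $a_i=\varphi_*(z_i)$ with $z_i\in Z$. After raising all these elements to a suitable $p$-power, Lemma 5.4 provides lifts $\tilde a_i,\tilde z_i\in HH^*(R)$ of even degree.

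A class $\alpha\in HH^*(R)$ with image $a\in H$ acts in two ways. First, it defines a natural endomorphism $\alpha_V$ of every $R$-module $V$, which induces the action of $a$ on $H_*(V)$. Second, under the equivalence $R\otimes R^{op}\simeq C_*(G\times G)$ we can restrict bimodules along the homomorphism $x\mapsto(x,\theta(x))$. The bimodule $R$ restricts to $U$. So $\alpha$ gives an endomorphism $\lambda(\alpha)$ of $U$, which induces multiplication by $a$ on $H_*(U)=H$.

{\it The upper bound.} Through $\lambda$, the space $T$ is a module over the polynomial ring on $\tilde a_1,\dots,\tilde a_r$. It is finitely generated, because $H$ is and because $\kk$ has a finite cell model. For $i\le s$ the endomorphism $\lambda(\tilde a_i)-(\tilde z_i)_U$ is a ghost, so it is nilpotent by Lemma 3.1 (a). The map induced by $(\tilde z_i)_U$ on $\kk\otimes^L_RU$ comes from an endomorphism of the right module $\kk$ of positive homological degree. It is therefore zero by (\ref{tor}). Hence $\tilde a_1,\dots,\tilde a_s$ act nilpotently on $T$. So $T$ has Krull dimension at most $r-s$, and $T(t)$ is rational with a pole of order at most $r-s$.

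{\it The lower bound.} Let $U'$ be the restriction of the bimodule $\cone(\tilde a_1)\otimes_R^L\cdots\otimes_R^L\cone(\tilde a_s)$. It is an iterated extension of $2^s$ shifted copies of $U$. The map $U\to U'$ identifies $H_*(U')$ with $H/(a_1,\dots,a_s)H$, so $H_*(U')(t)$ has a pole of order $r-s$.

For every $j\le r$, the element $a_j$ acts on $H_*(U')$ as multiplication by $\varphi_*(a_j)\in Z'$. This action is nilpotent, because $Z'/(a_1,\dots,a_s)$ is finite-dimensional. By Lemma 3.1 (a) there is $m$ such that $(\tilde a_j^m)_{U'}=0$ for all $j$. Put
$$W=\cone(\tilde a_1^m)\otimes_R^L\cdots\otimes_R^L\cone(\tilde a_r^m).$$
Then $U'$ is a direct summand of $W\otimes_R^LU'$. On the other hand, $H_*(W)=H/(a_1^m,\dots,a_r^m)H$ is finite-dimensional. So $W$, as a right module, is a finite iterated extension of shifted copies of $\kk$. Therefore $H_*(U')(t)\ll Q(t)T(t)$ for a polynomial $Q$. Hence the pole of $T(t)$ has order at least $r-s$. \hb

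{\bf Proof of Theorem 1.3 (iii).} If $X$ is $\F_p$-elliptic, the proof of (ii) shows that both conditions are equivalent to $r-s\le1$. It remains to see that each condition implies that $X$ is $\F_p$-elliptic. For the first condition this follows from (i). If $\dim(A_f)^{\le N}=O(N)$, then Lemma 3.2 gives $P^f(t)=O(\log\frac1{1-t})$ as $t\nearrow1$. By (\ref{comp}) the same bound holds for $P(t)$. By Lemma 5.3 we get $H(t)\le(1-t)^{-C}$ near $t=1$, so $H$ has polynomial growth. \hb

\section{Multiplicity of non-contractible closed geodesics}

We now combine Theorem 1.3 with the Morse theory of Section 2. Let $X$ be the universal cover of $M$. It is a simply connected finite complex, and every $g\in\pi_1(M)$ acts on it as a homeomorphism of finite order.

{\bf Proof of Theorem 1.1.} Suppose that $N_g(\infty)<\infty$ for some Finsler metric and some $g\ne1$. By Corollary 2.2, the Betti numbers of $\Lm^gX$ over $\F_p$ are bounded for every prime $p$. By Theorem 1.3 (i), $X$ is $\F_p$-elliptic for every $p$. By Theorem 1.3 (iii), $\dim(A_g)^{\le N}=O(N)$ for every $p$. This proves both assertions. \hb

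{\bf Proof of Theorem 1.2.} Choose $p$ such that $X$ is not $\F_p$-elliptic. By Theorem 1.3 (i), $\sum_{d\le N}b_d$ is not polynomially bounded. By Corollary 2.4, neither is $N_g(T)$.

If $H_*(\Om X;\F_p)$ grows exponentially, then $\rho<1$, and Theorem 1.3 (i) gives $\limsup\frac1d\log b_d=\log(1/\rho)$. With the constant $C$ of Corollary 2.4 we obtain
$$\limsup_{T\to\infty}\frac{\log N_g(T)}{T}\ge\frac1C\log\frac1\rho>0.$$
Finally, if $X$ is rationally hyperbolic, then $H_*(\Om X;\Q)$ grows exponentially \cite{FeH}. By the universal coefficient theorem, so does $H_*(\Om X;\F_p)$ for every $p$. \hb

\end{document}
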